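\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\F{\mathcal{F}}
\def\D{\mathcal{D}}
\def\eps{\varepsilon}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\ur}{\underline{r}}

\begin{document}

\title[The Support Theorem for Lipschitz vector fields]
{The Support Theorem in H\"older norm for Lipschitz vector fields, and the optimal modulus of continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For degenerate Stratonovich equations, the Wong-Zakai theorem and the Stroock-Varadhan Support Theorem are known when the diffusion vector fields have, roughly, two derivatives. We prove both theorems, in H\"older and modulus norms, for vector fields that are merely Lipschitz. More generally, consider concave moduli of continuity $\omega$ that are $O(r^\theta)$ for all $\theta<1$. Strong existence, pathwise uniqueness and both theorems hold whenever $\int_0 r\,\omega(r)^{-2}dr=\infty$, and uniqueness can fail whenever this integral converges. Beyond this threshold the Support Theorem still holds for every limit law of the Wong-Zakai approximations, provided the control equation has unique solutions.
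\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on the Support Theorem}

Let $B$ be a Brownian motion in $\R^d$, let $V_0,\dots,V_d$ be vector fields on $\R^N$, and let $V$ be the matrix with columns $V_1,\dots,V_d$. Consider on $[0,1]$ the Stratonovich equation
\begin{equation}\label{SDE}
dY=V_0(Y)\,dt+V(Y)\circ dB,\qquad Y_0=y_0,
\end{equation}
together with the control equation
\begin{equation}\label{ODE}
dy=V_0(y)\,dt+V(y)\,dh,\qquad y(0)=y_0,
\end{equation}
whose solution is denoted by $\Phi(h)$. The Wong-Zakai theorem says that $\Phi(B^n)\to Y$ for piecewise linear approximations $B^n$ of $B$. The Support Theorem \cite{SV} says that the support of the law of $Y$ is the closure of the set of paths $\Phi(h)$. H\"older versions are due to \cite{BGL}, \cite{MS}, and finer topologies are treated in \cite{GNS}, \cite{FV05}, \cite{OSK}. Following the $p$-variation argument of \cite{LQZ}, Friz \cite{F} deduced the H\"older version from continuity of the It\^o-map on H\"older rough paths, for vector fields that are $C^3$ and globally Lipschitz.

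The smoothness assumption has since been lowered. In \cite[Theorem 19.1]{FV10}, $V$ has a Lipschitz derivative and $V_0$ is Lipschitz. All versions for general degenerate vector fields that we know of, including \cite{GP}, \cite{OSK} and the recent \cite{LZZ}, need at least that $V$ is $C^1$ and that the It\^o-Stratonovich correction $\sum_j\nabla V_j\,V_j$ is locally Lipschitz.

The control equation, however, is well posed as soon as the fields are Lipschitz, and neither of the usual methods reaches this case. The correction is then only defined almost everywhere, while the law of $Y_t$ may be singular. Even for $V\in C^1$ the It\^o form of (\ref{SDE}) has a merely continuous drift, with no ellipticity to compensate. On the rough path side, Davie \cite{D} showed that below $C^2$ a rough differential equation may have several solutions, so there is no continuous It\^o-map to appeal to.

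We show that the assumption $C^3$ in the Support Theorem of \cite{F} can be deleted, and we determine how far below Lipschitz one can go.

\subsection{Definitions and outline}

Write $y_{s,t}=y_t-y_s$, $\la x=1+|x|$, $\|\cdot\|_p$ for the $L^p$-norm and $E_s=E[\,\cdot\,|\F_s]$. Matrices carry the operator norm. A {\it modulus} is a concave increasing function $\omega$ on $[0,1]$ with $\omega(r)=O(r^\theta)$ for every $\theta<1$. Throughout, the vector fields are {\it of class $\omega$} for some modulus $\omega$, that is,
$$
|V(x)-V(y)|\le\omega(r),\qquad |V_0(x)-V_0(y)|\le \omega(r)^2/r\qquad\text{if } |x-y|\le r\le1 .
$$
The decisive condition will be
\begin{equation}\label{Osgood}
\int_0^1\frac{r\,dr}{\omega(r)^2}=\infty .
\end{equation}
It holds for globally Lipschitz fields. For $\omega(r)=Kr\log^a(e/r)$, $0\le a\le 1$, it holds exactly when $a\le1/2$. By Osgood's criterion, it implies that (\ref{ODE}) has a unique solution for every absolutely continuous $h$.

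Since $V(Y)$ need not be a semimartingale, we use the bracket of Russo and Vallois \cite{RV}: $[V(Y),B]_t$ is the limit in probability, as $\tau\to0$, of
$$
\Gamma^\tau_t=\frac1\tau\int_0^{(t-\tau)^+}V(Y)_{r,r+\tau}\,B_{r,r+\tau}\,dr .
$$
A {\it solution} of (\ref{SDE}) is a continuous adapted process $Y$, on a filtered space carrying the Brownian motion $B$, such that
$$
A_t:=Y_t-Y_0-\int_0^tV(Y)\,dB=\int_0^tV_0(Y)\,dr+\tfrac12[V(Y),B]_t ,
$$
and $\|A_{s,t}\|_p\le C_p|t-s|^\gamma$ for some $\gamma>1/2$ and all $p<\infty$. In the proofs we also allow subintervals of $[0,1]$ and random initial values with all moments finite.

For Lipschitz fields the condition on $A$ says exactly that $Y$ is a semimartingale. Indeed, under either assumption $Y$ has a quadratic variation, and Cauchy-Schwarz gives $|[V(Y),B]_{s,t}|^2\le C(t-s)[Y]_{s,t}$. Hence $A$ has finite variation, $|\dot A|\le C\la Y$, and Gronwall's lemma gives the moment bound with $\gamma=1$. If moreover $V\in C^1$, the bracket is $\int\sum_j\nabla V_j\,V_j(Y)\,dr$ and we recover the classical notion.

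For a continuous increasing $\chi>0$ on $(0,1]$ put
$$
\|y\|_\chi=|y_0|+\sup_{s<t}\frac{|y_{s,t}|}{\chi(t-s)} ,
$$
and write $[y]_{\chi,I}$ for the supremum restricted to an interval $I$. Let $\psi(t)=\sqrt{t\log(e/t)}$, and fix any $\chi$ with $\psi(t)/\chi(t)\to0$ as $t\to0$. This includes the H\"older norms of all exponents below $1/2$. {\it On sets bounded in $\|\cdot\|_\psi$, uniform convergence implies convergence in $\|\cdot\|_\chi$}, as one sees by treating small and large $t-s$ separately. Finally, $\D$ is the set of piecewise linear paths from $0$, $B^n\in\D$ interpolates $B$ at the times $t_k=k/n$, and $Y^n=\Phi(B^n)$.

\medskip
{\bf Main result.} {\it Under (\ref{Osgood}), in particular for globally Lipschitz fields, equation (\ref{SDE}) has a pathwise unique strong solution $Y$, we have $\|Y^n-Y\|_\chi\to0$ in probability, and
\begin{equation}\label{supp}
\operatorname{supp}Y=\overline{\{\Phi(h):h\in\D\}}\quad\text{with respect to }\|\cdot\|_\chi .
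\end{equation}
For every modulus violating (\ref{Osgood}), uniqueness fails for some fields of class $\omega$ in the plane. Without (\ref{Osgood}), if (\ref{ODE}) has a unique solution for each $h\in\D$, then every limit law of $Y^n$ is the law of a solution satisfying (\ref{supp}).}
\medskip

In {\bf Section \ref{sec2}} we replace the correction by a Gaussian average at scale $\tau$ and show that solutions solve the resulting It\^o equation up to a small error. {\bf Section \ref{sec3}} proves the same for $Y^n$ and for solutions with perturbed vector fields. The key estimate is in {\bf Section \ref{sec4}}: the H\"older norm of a smooth Stratonovich flow is controlled by the {\it first} derivatives of its vector fields. {\bf Section \ref{sec5}} deduces well-posedness and the Wong-Zakai theorem, and gives the counterexample. The Support Theorem is proved in {\bf Section \ref{sec6}}.

\medskip
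{\bf Remarks:} (1) For It\^o equations, (\ref{Osgood}) is the uniqueness condition of Watanabe and Yamada \cite{WY}; see also \cite{FZ}. Their result does not apply here, because the correction has no such regularity. Our counterexample is adapted from theirs.

(2) For degenerate Stratonovich equations, flows defined for almost every starting point were constructed in \cite{Z}, assuming $V\in W^{2,2}_{loc}$. Wong-Zakai theorems with singular drift and elliptic noise are in \cite{LRS}. Brackets of non-smooth functions of Brownian motion were studied in \cite{FPS}.

(3) Several tools are borrowed. Section \ref{sec2} follows the pattern of stochastic sewing \cite{Le}. Energy estimates for operators in divergence form with rough coefficients are used in \cite{LL}, and their probabilistic counterpart is the forward-backward decomposition of \cite{LZ}. Telescoping along an almost Lipschitz flow goes back to \cite{D}, \cite{Sh}. The iteration in Section \ref{sec5} resembles Grigor'yan's test for non-explosion \cite{G}.

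(4) We make no claim about concave functions $\omega$ that fail to be $O(r^\theta)$ for some $\theta<1$, nor about the rough path lift of $Y$.

\section{Regularity of solutions}\label{sec2}

Let $\kappa=1/100$. Cutting a segment into pieces of length at most $\tau$ gives
\begin{equation}\label{lip}
|V(x)-V(y)|+|V_0(x)-V_0(y)|\le C\tau^{-\kappa}(|x-y|+\tau),\qquad 0<\tau\le1 .
\end{equation}
The same holds for every smaller $\kappa>0$, which will be needed once. In this section, constants depend on the fields only through the constant in (\ref{lip}) and $|V_0(0)|+|V(0)|$.

For $\rho>0$ and an $N\times d$ matrix $\sigma$ set
$$
G_\rho(x,\sigma)=\rho^{-1}E[V(x+\sigma B_\rho)B_\rho],\qquad G_\rho(x)=G_\rho(x,V(x)).
$$
For smooth $V$, $G_\rho$ tends to $\sum_j\nabla V_j\,V_j$ as $\rho\to0$. From $E[B_{u,u+\rho}\,|\,B_{u+\rho}]=\frac{\rho}{u+\rho}B_{u+\rho}$ and from (\ref{lip}) we get
\begin{gather}
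E\,G_\rho(x+\sigma B_u,\sigma)=G_{\rho+u}(x,\sigma),\label{semi}\\
|G_\rho(x,\sigma)-G_\rho(x',\sigma')|\le C\rho^{-1/2}\tau^{-\kappa}\big(|x-x'|+\sqrt\rho\,|\sigma-\sigma'|+\tau\big).\label{G1}
\end{gather}
Since $G_\rho(x,0)=0$, it follows that for $\tau\le 1$
\begin{equation}\label{G2}
|G_\tau(x)|\le C\tau^{-\kappa}\la x,\qquad |G_\tau(x)-G_\tau(x')|\le C\tau^{-1/2-\kappa}(|x-x'|+\tau).
\end{equation}

For a right-continuous adapted process $Z$ define
$$
A_t=Z_t-Z_0-\int_0^tV(Z)\,dB,\qquad R^\tau_t=A_t-\int_0^t(V_0+\tfrac12G_\tau)(Z)\,dr .
$$
The notation $X=O(c)$ means that $\|X\|_p\le C_p\,c$ for every $p<\infty$. We call $Z$ a {\it $\tau$-solution} if, for all $s<t$,
\begin{equation}\label{tausol}
Z_t=O(1),\qquad R^\tau_{s,t}=O\big(\tau^{1/3}(t-s+\tau)^{3/5}\big).
\end{equation}
It is always understood that the constants do not depend on $s$, $t$, $\tau$ or any approximation parameter. The exponents are chosen for convenience.

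\begin{theorem}\label{thm21}
(a) A $\tau$-solution is a $\tau'$-solution for every $\tau'\in[\tau,1]$. With $\delta=(t-s)\vee\tau$, it satisfies
\begin{equation}\label{incr}
Z_{s,t}=O(\delta^{1/2}),\quad A_{s,t}=O(\delta^{14/15}),\quad Z_{s,t}-V(Z_s)B_{s,t}=O(\delta^{14/15}).
\end{equation}
(b) A continuous adapted process $Y$ is a solution if and only if it is a $\tau$-solution for all $\tau\in(0,1]$. The constants in (\ref{tausol}) can then be chosen to depend on $Y$ only through the moments of $Y_0$.
\end{theorem}

We shall use the following inequality. If $X_r$ is $\F_{r+\tau}$-measurable, $E_rX_r=0$, and $X$ vanishes outside $[s,t]$, then for $p\ge2$
\begin{equation}\label{avg}
\Big\|\int_s^tX_r\,dr\Big\|_p\le C\Big(\frac{t-s}\tau+1\Big)^{1/2}\int_0^\tau\max_k\|X_{s+u+k\tau}\|_p\,du .
\end{equation}
Indeed, for fixed $u$ the $X_{s+u+k\tau}$ are martingale differences, and Burkholder's inequality applies. The proof of the next lemma is in the appendix.

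\begin{lemma}\label{lem22}
Let $p\ge4$, $\tau\le1$ and $\eps\ge\mu\tau^{1-\kappa}$. Suppose that for all $u,v\in[s,t]$ with $0\le v-u\le\tau$,
$$
\|\la{Z_u}\|_p\le\mu,\qquad \|Z_{u,v}-V(Z_u)B_{u,v}\|_p\le\eps .
$$
Put $\Delta=\mu\tau^{1/2-\kappa}(t-s+\tau)^{1/2}+\eps\tau^{-1/2-\kappa}(t-s)$. Then:

(i) $\|E_uG_\rho(Z_v)-G_{\rho+v-u}(Z_u)\|_p\le C\rho^{-1/2}\tau^{-\kappa}\eps$ for such $u,v$ and $\rho\le\tau$;

(ii) $\|\int_s^t(G_\tau-G_{\tau'})(Z)\,dr\|_p\le C\Delta$ for $\tau\le\tau'\le2\tau\wedge1$;

(iii) $\|\Gamma^\tau_t-\int_0^tG_\tau(Z)\,dr\|_{p/2}\le C\Delta$ if $s=0$, where $\Gamma^\tau$ is formed with $Z$.
\end{lemma}

For fixed $p\ge4$ put
$$
\mu_t=\sup_{r\le t}\|\la{Z_r}\|_p,\qquad
D_\tau=1+\sup_{s<t}\frac{\|R^\tau_{s,t}\|_p}{\mu_t\,\tau^{1/3}(t-s+\tau)^{3/5}} .
$$

\begin{lemma}\label{lem23}
Suppose $\mu_1<\infty$. Then $D_{\tau'}\le CD_\tau$ for $\tau\le\tau'\le1$. Moreover, for every $D$ there are $\tau_*>0$ and $C_*$ such that $\mu_1\le C_*\mu_0$ whenever $D_\tau\le D$ for some $\tau\le\tau_*$.
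\end{lemma}

{\bf Proof:} Let $0\le v-u\le\tau$ and $v\le t$. The definition of $R^\tau$ and (\ref{G2}) give $\|A_{u,v}\|_p\le CD_\tau\mu_t\tau^{14/15}$, hence $\|Z_{u,v}\|_p\le CD_\tau\mu_t\tau^{1/2}$. Applying (\ref{lip}) to $\int_u^vV(Z)_{u,r}\,dB_r$, we obtain
$$
\|Z_{u,v}-V(Z_u)B_{u,v}\|_p\le CD_\tau\mu_t\tau^{14/15}.
$$
For $\tau\le\tau'\le2\tau\wedge1$, Lemma \ref{lem22}(ii) now gives
\begin{align*}
\|R^{\tau'}_{s,t}-R^\tau_{s,t}\|_p&\le C\mu_t\tau^{1/2-\kappa}(t-s+\tau)^{1/2}+CD_\tau\mu_t\tau^{13/30-\kappa}(t-s)\\
&\le C\tau^{1/20}D_\tau\,\mu_t\,\tau^{1/3}(t-s+\tau)^{3/5}.
\end{align*}
Thus $D_{\tau'}\le(1+C\tau^{1/20})D_\tau$. The product of these factors over dyadic scales is bounded, which proves the first claim. Using it at scale $\tau_*$,
$$
\mu_t\le\mu_0+C\tau_*^{-\kappa}\Big(\int_0^t\mu_r^2\,dr\Big)^{1/2}+CD\tau_*^{1/3}\mu_t .
$$
Choose $\tau_*$ so that $CD\tau_*^{1/3}\le1/2$ and apply Gronwall's lemma. QED

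\medskip
{\bf Proof of Theorem \ref{thm21}.} Part (a) follows from Lemma \ref{lem23} and the first estimates in its proof, used at scale $\delta$.

For (b), either property implies $A_{s,t}=O(|t-s|^\gamma)$ for some $\gamma\in(1/2,1)$. Kolmogorov's criterion and Gronwall's lemma then give $Y_t=O(1)$. For this paragraph take $\kappa<\min(\gamma-1/2,1-\gamma,1/100)$. Lemma \ref{lem22} applies with $\eps=C\tau^\gamma$. Summing (ii) over dyadic scales and using (iii), we see that the bracket exists and that
\begin{equation}\label{brk}
[V(Y),B]_{s,t}-\int_s^tG_\tau(Y)\,dr=O\big(\tau^{1/2-\kappa}(t-s+\tau)^{1/2}+\tau^{\gamma-1/2-\kappa}(t-s)\big).
\end{equation}
So $Y$ is a solution exactly when $R^\tau_t\to0$ for all $t$ as $\tau\to0$. This proves the ``if'' part. For a solution, the left side of (\ref{brk}) equals $2R^\tau_{s,t}$. The choice $\tau=t-s$ shows that $A_{s,t}=O(|t-s|^{1-\kappa})$. Repeating the argument with $\gamma=1-\kappa$ gives $R^\tau_{s,t}=O(\tau^{1/2-2\kappa}(t-s+\tau)^{1/2})$.

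The constants so far may depend on $Y$, but the last bound shows that $D_\tau\to1$ as $\tau\to0$. Lemma \ref{lem23} with $D=2$ therefore gives (\ref{tausol}) with constants of the asserted kind. QED

\section{Approximations to solutions}\label{sec3}

\subsection{Piecewise linear approximations}

Assume here that (\ref{ODE}) has a unique solution for each $h\in\D$. Then $Y^n$ is a continuous function of the increments of $B^n$, and $Y^n_{t_k}$ is $\F_{t_k}$-measurable. Let $\ur$ be the last grid point not exceeding $r$, and define the adapted process
$$
Z^n_r=Y^n_{\ur}+V(Y^n_{\ur})B_{\ur,r}.
$$

\begin{theorem}\label{thm31}
$Z^n$ is a $1/n$-solution.
\end{theorem}

{\bf Proof:} Put $\tau=1/n$, $Z=Z^n$, $x=Y^n_{t_k}$ and $\xi=B_{t_k,t_{k+1}}$. The path $y(u)=Y^n_{t_k+u\tau}$, $0\le u\le1$, solves $\dot y=\tau V_0(y)+V(y)\xi$, so
\begin{equation}\label{gron}
|y(u)-x|\le C\la x(\tau+|\xi|)e^{C|\xi|}.
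\end{equation}
In particular $\mu_1<\infty$. Insert (\ref{gron}) twice into the equation, using (\ref{lip}) and the independence of $x$ and $\xi$. The first insertion gives $\|y(u)-x-uV(x)\xi\|_p\le C\mu_{t_k}\tau^{1-\kappa}$, and the second gives
$$
y(1)=x+\tau V_0(x)+\int_0^1V(x+uV(x)\xi)\,\xi\,du+e_k,\qquad\|e_k\|_p\le C\mu_{t_k}\tau^{3/2-2\kappa}.
$$
By Brownian scaling, the conditional mean of the integral given $\F_{t_k}$ is $\int_0^1u\tau G_{u^2\tau}(x)\,du=\frac12\int_0^\tau G_\rho(x)\,d\rho$. Hence
$$
y(1)=x+V(x)\xi+\tau V_0(x)+\tfrac12\int_0^\tau G_\rho(x)\,d\rho+m_k+e_k,
$$
with $E_{t_k}m_k=0$ and $\|m_k\|_p\le C\mu_{t_k}\tau^{1-\kappa}$. So the jumps of $Z$ up to time $t$ have norm at most $C\mu_t\tau^{1-\kappa}$, and Lemma \ref{lem22} applies with $\eps=C\mu_t\tau^{1-\kappa}$.

For grid points $s<t$,
\begin{align*}
R^\tau_{s,t}={}&-\int_s^tV(Z)_{\ur,r}\,dB_r-\int_s^tV_0(Z)_{\ur,r}\,dr+\sum_{s\le t_k<t}(m_k+e_k)\\
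&+\tfrac12\int_s^t\big(G_{r-\ur}(Z_{\ur})-G_\tau(Z_r)\big)\,dr .
\end{align*}
By (\ref{lip}) and Burkholder's inequality, the first line has norm at most
\begin{equation}\label{wzb}
C\mu_t\,\tau^{1/2-2\kappa}(t-s+\tau)^{1/2}.
\end{equation}
Up to an error of norm $C\mu_t\tau^{1-\kappa}$, the last integral equals
$$
\int_{s+\tau}^t\big(G_{r-\ur}(Z_{\ur})-G_\tau(Z_{r-\tau})\big)\,dr .
$$
This integrand has norm at most $C\mu_t(r-\ur)^{-\kappa}$. By Lemma \ref{lem22}(i), its conditional mean given $\F_{r-\tau}$ has norm at most $C\mu_t(r-\ur)^{-1/2}\tau^{1-2\kappa}$. So (\ref{avg}) bounds this integral by (\ref{wzb}) too. Moving $s$ and $t$ off the grid adds at most $C\mu_t\tau^{1-\kappa}$. Thus $D_\tau\le C$. Lemma \ref{lem23} bounds $\mu_1$ uniformly for large $n$, and only finitely many $n$ remain. QED

\medskip
The following form of L\'evy's modulus is also proved in the appendix.

\begin{lemma}\label{levy}
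Let $M=\int\sigma\,dB$ with $|\sigma|\le a$. There are $c,C,K_0>0$, depending only on $N$ and $d$, such that for $T\le1$ and $K\ge K_0$,
$$
P([M]_{\psi,[0,T]}>Ka)\le C(T/e)^{cK^2}.
$$
\end{lemma}

\begin{corollary}\label{tight}
The random variables $\|Y^n\|_\psi$ are tight, and $\sup_t|Y^n_t-Z^n_t|\to0$ in probability.
\end{corollary}

{\bf Proof:} On the grid, $Y^n=y_0+M^n+A^n$ with $M^n=\int V(Z^n)\,dB$. By (\ref{incr}) and Kolmogorov's criterion, the linear interpolation of $A^n$ from the grid has a $1/2$-H\"older norm that is $O(1)$. Also $\sup|M^n|=O(1)$. With (\ref{gron}), this shows that $\sup|Y^n|$ and $\sup|Z^n|$ are tight. By localization and Lemma \ref{levy}, so is $\|M^n\|_\psi$. This controls increments between grid points. Within one step, since $\psi(t)/t$ decreases,
$$
|Y^n_{s,t}|\le C\sup\la{Y^n}\,(1+\|B\|_\psi)\,\psi(t-s).
$$
Both claims follow. QED

\subsection{Approximations of the vector fields}

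\begin{lemma}\label{pert}
Let $W_0,W$ be Lipschitz fields that satisfy (\ref{lip}), and suppose
\begin{equation}\label{close}
|W_0(x)-V_0(x)|+|W(x)-V(x)|\le C\tau^{1-\kappa}\la x^2 .
\end{equation}
Then a solution for $W_0,W$ is a $\tau$-solution for $V_0,V$. The constants do not depend on the Lipschitz constants of $W_0,W$.
\end{lemma}

{\bf Proof:} By Theorem \ref{thm21}(b) it is a $\tau$-solution for $W_0,W$. By (\ref{G1}) and (\ref{close}), the two functions $G_\tau$ differ by at most $C\tau^{1/2-\kappa}\la x^2$. So the two remainders $R^\tau_{s,t}$ differ by $O(\tau^{1-\kappa}(t-s)^{1/2}+\tau^{1/2-\kappa}(t-s))$. QED

\subsection{Passage to the limit}

\begin{lemma}\label{closed}
Let $Z^n$ be $\tau_n$-solutions from $y_0$, with $\tau_n\to0$. Let $X^n$ be continuous processes with $\sup|X^n-Z^n|\to0$ in probability. If $(X^n,B)$ converges in law to $(Y,B)$ in the uniform topology, then $Y$ is a solution in the filtration generated by $(Y,B)$.
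\end{lemma}

{\bf Proof:} Independence of the increments of $B$ from the past passes to the limit. By (\ref{incr}) and (\ref{lip}), the Riemann sums of mesh $\delta\ge\tau_n$ approximate $\int V(Z^n)\,dB$ up to $O(\delta^{1/2-\kappa})$. Hence, for fixed $\tau$, the remainder $R^\tau_{s,t}$ of $Z^n$ converges in law to that of $Y$. By Theorem \ref{thm21}(a) and Fatou's lemma, $Y$ satisfies (\ref{tausol}) for every $\tau$. Now apply Theorem \ref{thm21}(b). QED

\section{H\"older regularity of stochastic flows}\label{sec4}

Smooth compactly supported vector fields generate a Stratonovich flow of diffeomorphisms $\phi_{s,t}$. Its derivatives have moments of all orders, and $\phi_{s,t}$ is independent of $\F_s$; see \cite{K}. The usual moment bounds for $\nabla\phi_{s,t}$ involve second derivatives of the fields. These disappear after an integration in space.

\begin{theorem}\label{thm41}
Let $W_0,\dots,W_d$ be smooth and supported in the ball of radius $\ell$, with $|\nabla W_0|\le L$ and $|\nabla W_j|^2\le L$ for $j\ge1$. Let $p>N$ be an even integer. Then
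$$
|\phi_{s,t}(x)-\phi_{s,t}(y)|\le|x-y|+H_{s,t}|x-y|^{1-N/p}\qquad\text{for all }x,y,
$$
where $H_{s,t}$ is independent of $\F_s$ and $\|H_{s,t}\|_p\le C\ell^{N/p}e^{CL(t-s)}$, with $C=C(N,d,p)$.
\end{theorem}

{\bf Proof:} Take $s=0$. The pair $(\phi_{0,t}(x),\nabla\phi_{0,t}(x)v)$ solves the Stratonovich equation on $\R^{2N}$ with vector fields
$$
\widetilde W_j(x,v)=(W_j(x),\nabla W_j(x)v).
$$
Thus $u(t,x,v)=E|\nabla\phi_{0,t}(x)v|^p$ solves
$$
\partial_tu=\widetilde W_0u+\tfrac12\sum_{j\ge1}\widetilde W_j^2u .
$$
It is a homogeneous polynomial of degree $p$ in $v$, with smooth coefficients. Let $w(v)=(1+|v|^2)^{-p-N}$. Then $\operatorname{div}(w\widetilde W_j)=c_jw$, where
$$
c_j=2\operatorname{div}W_j-2(p+N)\frac{v\cdot\nabla W_j\,v}{1+|v|^2}.
$$
In particular $|c_j|\le C|\nabla W_j|$.

Integrate by parts over $\{|x|\le\ell\}\times\R^N$. There are no boundary terms, since the fields vanish at $|x|=\ell$ and the flux through $|v|=r$ is at most a constant times $r^{-N}$. We get
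\begin{align*}
\frac d{dt}\int u^2w&=-\int c_0u^2w-\sum_{j\ge1}\int\big((\widetilde W_ju)^2+c_ju\,\widetilde W_ju\big)w\\
&\le\int\Big(|c_0|+\tfrac14\sum_{j\ge1}c_j^2\Big)u^2w\le CL\int u^2w .
\end{align*}
Hence $\int u^2w\le C\ell^Ne^{CLt}$, and by Cauchy-Schwarz
$$
\int_{|x|\le\ell}E|\nabla\phi_{0,t}(x)|^p\,dx\le C\int_{|x|\le\ell}\int_{|v|\le1}u\,dv\,dx\le C\ell^Ne^{CLt}.
$$
The map $\phi_{0,t}-\mathrm{id}$ vanishes outside the ball. Morrey's inequality therefore gives the claim with $H_{0,t}=C\|\nabla\phi_{0,t}-I\|_{L^p(\R^N)}$. QED

\medskip
Put $\Lambda(r)=(\omega(r)/r)^2$. This function is non-increasing and bounded below by $\omega(1)^2>0$.

\begin{corollary}\label{stab}
Let $p\ge100N$ be even, let $\tau$ be small enough, and let $Z,Z'$ be $\tau$-solutions driven by the same $B$. If $\|Z_s-Z'_s\|_p\le\tau$, then for $t\ge s$
$$
\|Z_t-Z'_t\|_p\le C\tau^{1/25}e^{C\Lambda(\tau)(t-s)} .
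$$
\end{corollary}

{\bf Proof:} Let $\eta_\tau$ be a standard mollifier at scale $\tau$. Let $\zeta$ be a smooth cutoff that equals $1$ on the unit ball and vanishes outside the ball of radius $2$. Put $W_j(x)=\zeta(\tau x)(V_j*\eta_\tau)(x)$. Since the $V_j$ grow at most linearly, the cutoff contributes only a bounded term to $\nabla W_j$. So these fields satisfy (\ref{lip}) and (\ref{close}) uniformly in $\tau$, and Theorem \ref{thm41} applies with $\ell=2/\tau$ and $L=C\Lambda(\tau)$. Let $\phi$ be their flow and put $T=\tau^{2/3}$.

For fixed $u$, the process $v\mapsto\phi_{u,v}(Z_u)$ is a $\tau$-solution by Lemma \ref{pert}. Let
$$
e=\sup_{u\le v\le(u+T)\wedge1}\|Z_v-\phi_{u,v}(Z_u)\|_p .
$$
Subtracting the two equations and using (\ref{lip}), (\ref{G2}) and (\ref{tausol}),
$$
e\le C\big(\tau^{-\kappa}T^{1/2}+\tau^{-1/2-\kappa}T\big)(e+\tau)+C\tau^{1/3}T^{3/5}.
$$
The factor in front of $e+\tau$ tends to $0$ with $\tau$, so $e\le CT^{11/10}$.

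Now divide $[s,t]$ by points $u_i$ into at most $2/T$ intervals of length at most $T$, and write
$$
Z_t-\phi_{s,t}(Z_s)=\sum_i\Big(\phi_{u_{i+1},t}(Z_{u_{i+1}})-\phi_{u_{i+1},t}\big(\phi_{u_i,u_{i+1}}(Z_{u_i})\big)\Big).
$$
In the $i$th term both arguments are independent of $H_{u_{i+1},t}$. Since $N/p\le0.01$, the sum has norm at most
$$
CT^{-1}\,\tau^{-0.01}\,(T^{1.1})^{0.99}\,e^{C\Lambda(\tau)(t-s)}\le C\tau^{1/25}e^{C\Lambda(\tau)(t-s)} .
$$
The same holds for $Z'$. Finally, Theorem \ref{thm41} gives $\|\phi_{s,t}(Z_s)-\phi_{s,t}(Z'_s)\|_p\le C\tau^{0.98}e^{C\Lambda(\tau)(t-s)}$. QED

\section{Well-posedness and the Wong-Zakai theorem}\label{sec5}

\begin{theorem}\label{thm51}
Assume (\ref{Osgood}). Then (\ref{SDE}) has a solution $Y$ adapted to the completed filtration of $B$, every solution driven by $B$ is indistinguishable from $Y$, and $\|Y^n-Y\|_\chi\to0$ in probability.
\end{theorem}

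{\bf Proof:} Let $p=100N$. We claim that two $\tau$-solutions from $y_0$ satisfy
\begin{equation}\label{cauchy}
\sup_t\|Z_t-Z'_t\|_p\to0\qquad\text{as }\tau\to0,
\end{equation}
at a rate that depends on $Z,Z'$ only through the constants in (\ref{tausol}).

Put $\tau_k=\exp(-50^k)$ and $s_k=c\,50^k/\Lambda(\tau_k)$. By Theorem \ref{thm21}(a), $Z$ and $Z'$ are $\tau_k$-solutions whenever $\tau_k\ge\tau$. If $c$ is small and $k$ is large, Corollary \ref{stab} shows that a distance at most $\tau_k$ at time $s$ stays at most $\tau_k^{1/50}=\tau_{k-1}$ up to time $s+s_k$. Since $\Lambda$ is non-increasing,
$$
\int_{\tau_{k+1}}^{\tau_k}\frac{r\,dr}{\omega(r)^2}=\int_{\tau_{k+1}}^{\tau_k}\frac{dr}{r\Lambda(r)}\le\frac{49\cdot50^k}{\Lambda(\tau_k)} .
$$
So $\sum s_k=\infty$ by (\ref{Osgood}). Given a large $j$, choose $k$ with $s_{j+1}+\dots+s_k\ge1$. For $\tau\le\tau_k$, apply the previous step at the scales $\tau_k,\tau_{k-1},\dots,\tau_{j+1}$ in turn. The distance stays at most $\tau_j$ on all of $[0,1]$, which proves (\ref{cauchy}).

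Uniqueness follows from (\ref{cauchy}) and Theorem \ref{thm21}(b). By (\ref{cauchy}) and Theorem \ref{thm31}, $Z^n_t$ is Cauchy in $L^p$ for each $t$. By Corollary \ref{tight}, $Y^n$ then converges in probability to a continuous process $Y$, uniformly and hence in $\|\cdot\|_\chi$. The limit is adapted to $B$ because each $Z^n$ is, and it is a solution by Lemma \ref{closed}. QED

\medskip
{\bf Remark:} For Lipschitz fields $\Lambda$ is bounded, and Corollary \ref{stab} gives $Y^n_t-Y_t=O(n^{-1/25})$. We have not tried to optimize this rate. Also $Y^n_{s,t}=O(|t-s|^{1/2})$. By interpolation, Kolmogorov's criterion and Borel-Cantelli, $Y^n\to Y$ almost surely in every H\"older norm of exponent below $1/2$.

\begin{theorem}\label{thm52}
Let $\omega$ be a modulus violating (\ref{Osgood}). There are bounded fields of class $\omega$, with $N=d=2$ and $V_0=0$, such that (\ref{SDE}) with $y_0=0$ has both the zero solution and a solution of different law. If $\int_0dr/\omega(r)=\infty$, then $\Phi(h)=0$ for all $h\in\D$, so (\ref{supp}) fails for the second solution.
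\end{theorem}

{\bf Proof:} Let $f(r)=\int\omega(ur\wedge1)\eta(u)\,du$, where $\eta$ is a smooth probability density supported in $[1/2,1]$. Then $f$ is concave, non-decreasing, bounded and smooth on $(0,\infty)$, and $\omega/2\le f\le\omega$ on $[0,1]$. The field $V(x)=f(|x|)I$ is of class $\omega$ and vanishes at $0$, so zero is a solution.

Let $f_n(r)=f(\sqrt{r^2+n^{-2}})$, and let $X^n$ be the solution from $0$ for the smooth field $f_n(|x|)I$. By Lemma \ref{pert}, $X^n$ is a $1/n$-solution for $V$. Theorem \ref{thm21}, applied to the smooth fields, gives $X^n_{s,t}=O(|t-s|^{1/2})$. So a subsequence of $(X^n,B)$ converges in law to some $(Y,B)$, and $Y$ is a solution by Lemma \ref{closed}.

The generator $\frac12f_n\operatorname{div}(f_n\nabla\,\cdot\,)$ of $X^n$ maps $u_n(|x|)$ to $1$, where
$$
u_n(r)=2\int_0^r\frac1{sf_n(s)}\int_0^s\frac{v\,dv}{f_n(v)}\,ds\le2\int_0^r\frac{s\,ds}{f(s)^2}.
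$$
Here we used that $f_n\ge f$ and that $v/f(v)$ is non-decreasing. Choose $r>0$ so that the right side is at most $1/2$. The exit time of $X^n$ from the ball of radius $r$ then has mean at most $1/2$. Hence $P(\sup_{t\le1}|X^n_t|\ge r)\ge1/2$, and this bound passes to $Y$. The last assertion is Osgood's criterion. QED

\section{Application to the Support Theorem}\label{sec6}

By $\operatorname{supp}Y$ we mean the set of paths $y$ with $\|y\|_\chi<\infty$ such that $P(\|Y-y\|_\chi<\eps)>0$ for every $\eps>0$. The harder inclusion in (\ref{supp}) comes from the following substitute for continuity of the It\^o-map. It does not need (\ref{Osgood}).

\begin{theorem}\label{thm61}
Let $Y$ be any solution, and let $h$ be a Lipschitz path for which (\ref{ODE}) has a unique solution. Put
$$
U_k=\{|B_{t_k,t_{k+1}}-h_{t_k,t_{k+1}}|\le n^{-2}\},\qquad Q_n=P\big(\,\cdot\,\big|\,U_0\cap\dots\cap U_{n-1}\big).
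$$
Then $Q_n(\|Y-\Phi(h)\|_\chi>\eps)\to0$ for every $\eps>0$.
\end{theorem}

{\bf Proof:} Put $T=1/n$, $\tau=T^{3/2}$ and $b=\sup|\Phi(h)|+1$.

{\it Step 1: expansion over one step.} Let $S\in\F_{t_k}$ be a subset of $\{|Y_{t_k}|\le b\}$ of positive probability. Under $P(\cdot|S)$, $Y$ is still a solution on $[t_k,1]$, and by Theorem \ref{thm21}(b) its constants do not depend on $S$. So the estimates of Steps 1 and 2 hold conditionally on $\F_{t_k}$, uniformly on $\{|Y_{t_k}|\le b\}$. We write them for $k=0$, with $x=Y_0$ and $|x|\le b$.

Set $g(z)=V(x+V(x)z)-V(x)$ and, for a path $w$ on $[0,T]$,
$$
J(w)=\int_0^{T-\tau}\frac{g(w_r)+g(w_{r+\tau})}2\,\frac{w_{r,r+\tau}}\tau\,dr .
$$
We claim that
\begin{equation}\label{exp}
Y_{0,T}=V(x)B_T+V_0(x)T+J(B)+O(T^{11/10}).
\end{equation}
Let $F_r=V(Y_r)-V(x)$. By (\ref{incr}) and (\ref{lip}), $F_r-g(B_r)=O(T^{14/15-\kappa})$. Therefore
$$
J(B)=\frac1\tau\int_0^{T-\tau}F_rB_{r,r+\tau}\,dr+\tfrac12\Gamma^\tau_T+O(T^{1+14/15-\kappa}\tau^{-1/2}),
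$$
and the error is $O(T^{1.17})$. By stochastic Fubini, the first term is the It\^o integral of $u\mapsto\tau^{-1}\int_{(u-\tau)^+}^{u\wedge(T-\tau)}F_r\,dr$. This integrand differs from $F_u$ by $O(\tau^{1/2-\kappa})$ on $[\tau,T-\tau]$ and by $O(T^{1/2-\kappa})$ elsewhere. So the first term is $\int_0^TF\,dB+O(T^{1.23})$. By Lemma \ref{lem22}(iii) with $\eps=C\tau^{14/15}$, we have $\Gamma^\tau_T=\int_0^TG_\tau(Y)\,dr+O(T^{1.23})$. Finally, $\int_0^TV_0(Y)_{0,r}\,dr=O(T^{3/2-\kappa})$ and $R^\tau_{0,T}=O(T^{11/10})$. This proves (\ref{exp}).

{\it Step 2: time reversal.} The bridge $\beta_r=B_r-(r/T)B_T$ is independent of $(\F_0,B_T)$. Its law is invariant under $r\mapsto T-r$, while $J$ changes sign under this reversal. So $m_0=J(\beta)$ has mean zero given $(\F_0,B_T)$. Moreover
$$
m_0=O(T^{3/2-\kappa}\tau^{-1/2})=O(T^{0.74}).
$$
On $U_0$ we have $|B_T|\le CT$, so (\ref{lip}) gives
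$$
1_{U_0}\big(J(B)-J(\beta)\big)=O(T^{2-\kappa}\tau^{-1/2}+T^{3/2-\kappa})=O(T^{1.24}).
$$
Together with (\ref{exp}),
\begin{equation}\label{step}
Y_{0,T}=V(x)h_{0,T}+V_0(x)T+m_0+e_0,\qquad1_{U_0}e_0=O(T^{11/10}).
\end{equation}

We also need to control the path inside the step. By (\ref{incr}) and Kolmogorov's criterion, $[A]_{\psi,[0,T]}=O(T^{13/30})$ and $\sup_{r\le T}|Y_{0,r}|=O(T^{1/2})$. So both are at most $1$, outside an event whose probability is smaller than any power of $T$. Lemma \ref{levy}, applied with $\sigma=V(Y)1_{|Y|\le b+1}$, then gives a constant $K$ with
\begin{equation}\label{inside}
P([Y]_{\psi,[0,T]}>K\,|\,\F_0)\le CT^{3d/2+2}.
\end{equation}

{\it Step 3: conditioning.} We have $P(U_k)\ge cT^{3d/2}$. For $\F_{t_{k+1}}$-measurable $X$,
$$
E_{Q_n}[X\,|\,\F_{t_k}]=E_{t_k}[X1_{U_k}]/P(U_k).
$$
Define $m_k,e_k$ as in (\ref{step}) on $\{|Y_{t_k}|\le b\}$, and as zero elsewhere. Under $Q_n$ the $m_k$ are martingale differences of size $O(T^{0.74})$. Since (\ref{step}) holds in every $L^p$, H\"older's inequality gives $e_k=O(T^{21/20})$ under $Q_n$. Hence, under $Q_n$,
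$$
\sum_{k\le i<l}(m_i+e_i)=O\big(T^{1/20}(t_l-t_k)^{1/2}\big).
$$
By union bounds and (\ref{inside}), the following two properties hold with $Q_n$-probability tending to one:
\begin{gather*}
\Big|\sum_{k\le i<l}(m_i+e_i)\Big|\le T^{1/40}(t_l-t_k)^{1/2}\qquad\text{for all }k<l,\\
[Y]_{\psi,[t_k,t_{k+1}]}\le K\qquad\text{whenever }|Y_{t_k}|\le b .
\end{gather*}

Consider a path with these properties. Let $t_*$ be the first grid point at which $|Y|>b$, or $1$ if there is none. By (\ref{step}), $\|Y_{\cdot\wedge t_*}\|_\psi$ is bounded independently of $n$, and $Y$ satisfies the integral form of (\ref{ODE}) on $[0,t_*]$ up to an error tending uniformly to zero. Take any sequence of such paths with $n\to\infty$. By Arzel\`a-Ascoli, along a subsequence $t_*$ converges to some $t_\infty$, and the stopped paths converge uniformly to a solution of (\ref{ODE}) on $[0,t_\infty]$. This solution extends to $[0,1]$ by Peano's theorem and linear growth, so it agrees with $\Phi(h)$. By the choice of $b$, we get $t_*=1$ for large $n$. Thus these paths converge to $\Phi(h)$ uniformly, and hence in $\|\cdot\|_\chi$. QED

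\begin{corollary}[Support Theorem]\label{cor62}
Suppose (\ref{ODE}) has a unique solution for each $h\in\D$. Then the laws of $Y^n$ on $C([0,1],\R^N)$ are tight, and each limit point is the law of a solution $Y$ with
$$
\operatorname{supp}Y=\overline{\{\Phi(h):h\in\D\}}\quad\text{with respect to }\|\cdot\|_\chi .
$$
Under (\ref{Osgood}), and in particular for globally Lipschitz vector fields, this describes the support of the unique solution of (\ref{SDE}).
\end{corollary}

{\bf Proof:} Tightness is Corollary \ref{tight}, and limit points are solutions by Lemma \ref{closed}. Let $\mathcal S_K$ be the uniform closure of $\{\Phi(h):h\in\D,\ \|\Phi(h)\|_\psi\le K\}$. It is contained in the $\|\cdot\|_\chi$-closure of $\Phi(\D)$. By the portmanteau theorem,
$$
P(Y\in\mathcal S_K)\ge\inf_nP(\|Y^n\|_\psi\le K),
$$
which tends to $1$ as $K\to\infty$. This gives one inclusion. The events $U_0\cap\dots\cap U_{n-1}$ have positive probability, so Theorem \ref{thm61} gives the other. The last statement follows from Theorem \ref{thm51}. QED

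\medskip
{\bf Remarks:} (1) The first part of the corollary covers all log-Lipschitz fields, for which uniqueness can fail by Theorem \ref{thm52}.

(2) Under (\ref{Osgood}), $\D$ may be replaced by the Cameron-Martin space or by the dyadic piecewise linear paths. Indeed, if $h^n\to h$ in Cameron-Martin norm, the paths $\Phi(h^n)$ are bounded in $1/2$-H\"older norm, and they converge to $\Phi(h)$ by uniqueness.

(3) The range of norms cannot be enlarged. If $\psi/\chi$ does not tend to $0$, then by L\'evy's theorem $B$ stays almost surely at a fixed positive $\|\cdot\|_\chi$-distance from all Lipschitz paths. So (\ref{supp}) fails already for $Y=B$.

\appendix

\section{Proofs of Lemmas \ref{lem22} and \ref{levy}}

{\bf Proof of Lemma \ref{lem22}.} (i) By (\ref{semi}),
$$
G_{\rho+v-u}(Z_u)=E_uG_\rho\big(Z_u+V(Z_u)B_{u,v},\,V(Z_u)\big).
$$
Compare this with $E_uG_\rho(Z_v,V(Z_v))$ by means of (\ref{G1}). The first arguments differ by at most $\eps$ in $L^p$. For the second arguments, (\ref{lip}) gives
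$$
\sqrt\rho\,\|V(Z)_{u,v}\|_p\le C\tau^{1/2-\kappa}(\mu\tau^{1/2}+\eps)\le C\eps .
$$
Since also $\tau\le\eps$, the claim follows.

(ii) If $t-s\le\tau$, use (\ref{G2}). Otherwise put $a=\tau'-\tau\le\tau$. Up to boundary terms of norm at most $C\mu\tau^{1-\kappa}$, the integral equals
$$
\int_s^{t-a}\big(G_\tau(Z_{r+a})-G_{\tau'}(Z_r)\big)\,dr .
$$
The integrand has norm at most $C\mu\tau^{-\kappa}$. By (i), its conditional mean given $\F_r$ has norm at most $C\tau^{-1/2-\kappa}\eps$. Subtract this mean and apply (\ref{avg}).

(iii) By (\ref{lip}) and H\"older's inequality, $\tau^{-1}V(Z)_{r,r+\tau}B_{r,r+\tau}$ differs from
$$
X_r=\tau^{-1}\big(V(Z_r+V(Z_r)B_{r,r+\tau})-V(Z_r)\big)B_{r,r+\tau}
$$
by at most $C\tau^{-1/2-\kappa}\eps$ in $L^{p/2}$. We have $\|X_r\|_p\le C\mu\tau^{-\kappa}$ and $E_rX_r=G_\tau(Z_r)$. Apply (\ref{avg}) to $X_r-G_\tau(Z_r)$, and use (\ref{G2}) on the remaining interval $[(t-\tau)^+,t]$. QED

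\medskip
{\bf Proof of Lemma \ref{levy}.} The exponential martingale inequality gives
$$
P\big(|M_{u,v}|>\lambda a\,\psi(v-u)\big)\le C\big((v-u)/e\big)^{c\lambda^2}.
$$
For $c\lambda^2\ge2$, the sum of these bounds over all dyadic subintervals of $[0,T]$ is at most $C(T/e)^{c\lambda^2}$. Outside the union of these events, dyadic chaining and the inequality $\sum_{k\ge j}\psi(2^{-k}T)\le C\psi(2^{-j}T)$ give $[M]_{\psi,[0,T]}\le C\lambda a$. QED

\end{document}
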